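\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\mathfrak e}
\newcommand{\one}{{\bf 1}}
\newcommand{\sing}{\mathrm{sing}}

\title{Singular spectrum of unimodular random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove two universal bounds on the singular spectrum of the adjacency operator of a unimodular random tree. First, its expected mass in $[\lambda,\lambda+1]$ is at most $C/(1+\lambda^2)$, where $C$ is an absolute constant. Second, if all degrees lie in $\{\delta,\ldots,\Delta\}$, the spectrum is almost surely purely absolutely continuous on $\{|\lambda|>C(\Delta/\delta)^{3/2}\}$. It follows that every unimodular random tree with $\EE[\deg(o)]^3>C\,\EE[\deg(o)^2]$ has absolutely continuous spectrum with positive probability. No independence, mixing or closeness to a periodic model is required. This applies in particular to every invariant percolation of density at least $C/\sqrt d$ on the $d$-regular tree, and it yields eigenvector delocalization for deterministic irregular graphs of large girth.
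\end{abstract}

\section{Introduction}
\subsection{Motivations}
Many sequences of sparse graphs converge locally to a unimodular random tree $(T,o)$. The mean of the spectral measure $\mu_{(T,o)}$ is then the limiting eigenvalue distribution, while the Lebesgue decomposition of $\mu_{(T,o)}$ itself carries information on eigenvectors \cite{Bor,AS}. The \emph{quantum percolation} problem is to decide whether $\mu_{(T,o)}$ has an absolutely continuous part.

For the atoms of the mean measure $\mu_\cL$, where $\cL$ is the law of $(T,o)$, there is a general theory. Bordenave, Sen and Vir\'ag \cite{BSV} bounded their total mass in terms of the first two moments of the degree. Salez \cite{Sal} showed that each of them is produced by finite subtrees. Since the eigenvalues of a tree on $n$ vertices satisfy $1+\lambda^2\le n$, his results contain the following two estimates.

\begin{theorem}[\cite{Sal}]\label{th:atoms}
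Let $\cL$ be a unimodular law on trees. Then $\mu_\cL(\{\lambda\})\le 1/(1+\lambda^2)$ for all $\lambda\in\R$. If the degrees lie in $\{\delta,\ldots,\Delta\}$ with $\delta\ge3$, then every atom satisfies $1+\lambda^2<\frac{\Delta-2}{\delta-2}$.
\end{theorem}

This says nothing about singular continuous spectrum. Nor does it exclude Anderson localization, because eigenvalues that vary with the realization leave no atom in the mean.

Absolutely continuous spectrum has been established in more structured settings. These include periodic trees \cite{ABS}, and regular or periodic trees with independent or weakly correlated potentials \cite{Klein,ASW,FHS,KLW,AW}. They also include Galton--Watson trees that are close to a periodic tree \cite{Keller,Bor} or, by a theorem of Arras and Bordenave \cite{AB}, whose offspring law has small relative variance. Bordiga, Cipolloni and Salvi \cite{BCS} recently proved that the \emph{mean} measure of every supercritical Galton--Watson tree has an absolutely continuous part. However, Becker and Oltman \cite{BO} showed that $\mu_{(T,o)}$ is purely singular for slightly supercritical Bernoulli percolation on a regular tree.

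The positive results above rest on periodicity or on some decorrelation between branches. Geometry alone is not enough: a radial tree whose branching numbers are bounded and not eventually periodic has no absolutely continuous spectrum, however large they are \cite{BF}. This suggests the following question.

\begin{question}\label{q}
Does unimodularity, together with a condition on the degree distribution only, force the presence of absolutely continuous spectrum?
\end{question}

We show that it does, by proving counterparts of both estimates in Theorem \ref{th:atoms} for the entire singular part of $\mu_{(T,o)}$.

\subsection{Unimodular networks and their spectral measures}
We follow \cite{AL,Survey}. Graphs are locally finite, and $\partial x$ is the set of neighbors of $x$.

\paragraph{Unimodular networks.} A random connected rooted graph $(G,o)$ is \emph{unimodular} if it obeys the \emph{Mass Transport Principle}
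\[
\EE\Big[\sum_{x}f(G,o,x)\Big]=\EE\Big[\sum_{x}f(G,x,o)\Big]
\]
for all non-negative Borel functions $f$ of isomorphism classes of doubly-rooted graphs. Local weak limits of finite graphs are unimodular. A property that holds almost surely at the root holds almost surely at all vertices \cite[Lemma 2.3]{AL}.

\paragraph{Spectral measures.} Let $(\e_x)$ be the canonical basis of $\ell^2(V)$, and let $A$ be the adjacency operator, defined on finitely supported functions. We call the graph \emph{self-adjoint} if $A$ is essentially self-adjoint, and we then write $A$ for its closure. Unimodular graphs are almost surely self-adjoint \cite[Proposition 2.2]{Survey}. We let $\mu_{(G,o)}$ be the spectral measure of $A$ at $\e_o$. For the weak topology, it is a continuous function of the self-adjoint rooted graph $(G,o)$ (see \cite[Section 1.2]{Sal}). On a tree, it is symmetric.

We write $\mu^\sing_{(G,o)}$ for its singular part (pure point plus singular continuous). For $(G,o)\sim\cL$, we set
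\[
\mu_\cL:=\EE\big[\mu_{(G,o)}\big],\qquad \sigma_\cL:=\EE\big[\mu^\sing_{(G,o)}\big].
\]
The singular part is taken \emph{before} averaging. Thus $\sigma_\cL$ dominates the singular part of $\mu_\cL$, and it also counts all localized states.

\subsection{Main results}
Throughout, $C$ is an absolute constant whose value may change from one statement to the next.

\begin{theorem}[Mass of the singular spectrum]\label{th:mass}
For every unimodular law $\cL$ on trees and every $\lambda\in\R$,
\begin{equation}\label{eq:mass}
\sigma_\cL([\lambda,\lambda+1])\le\frac{C}{1+\lambda^2}.
\end{equation}
In particular, $\sigma_\cL(\{|\lambda|\ge t\})\le C/t$ for all $t>0$.
\end{theorem}

There is no assumption on the degrees, not even a finite mean. The bound (\ref{eq:mass}) is optimal up to the value of $C$: the uniformly rooted star with $k$ leaves has an atom of mass $1/(1+k)$ at $\sqrt k$.

A tree with typical degree $d$ has a positive fraction of its spectral mass at scale $\sqrt d$, where Theorem \ref{th:mass} leaves little room for singular spectrum. This answers Question \ref{q}.

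\begin{corollary}[Two-moment criterion]\label{co:moments}
Let $(T,o)$ be a unimodular random tree such that
\begin{equation}\label{eq:moments}
\EE[\deg(o)]^3>C\,\EE[\deg(o)^2].
\end{equation}
Then $\mu_{(T,o)}$ has a non-zero absolutely continuous part with positive probability.
\end{corollary}

If the degrees are at most $\Delta$, it suffices that $\EE[\deg(o)]>\sqrt{C\Delta}$. Unlike the criterion of \cite{AB}, condition (\ref{eq:moments}) allows the relative variance of the degree to be arbitrarily large. For instance, it holds for all large $c$ when $\deg(o)$ is mixed Poisson with parameter $c\xi$, where $\xi$ is any non-zero square-integrable weight. This covers local limits of block models and of inhomogeneous random graphs.

The cluster of the root in an invariant percolation on a regular tree is unimodular \cite{AL}. H\"aggstr\"om \cite{Hag} proved that an edge density of $2/d$ forces infinite clusters, whatever the dependence between edges. We obtain a quantum version of his theorem.

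\begin{corollary}[Dependent quantum percolation]\label{co:perco}
Consider any automorphism-invariant bond percolation on the $d$-regular tree in which each edge is open with probability at least $C/\sqrt d$. With positive probability, the cluster of the root has absolutely continuous spectrum.
\end{corollary}

When the degrees are bounded from both sides, the singular spectrum disappears altogether outside a central window.

\begin{theorem}[Support of the singular spectrum]\label{th:support}
Let $\cL$ be a unimodular law on trees with degrees in $\{\delta,\ldots,\Delta\}$, where $1\le\delta\le\Delta<\infty$. Almost surely, the spectrum of $A$ is purely absolutely continuous on
\[
\left\{\lambda\in\R\colon|\lambda|>10^5\left(\Delta/\delta\right)^{3/2}\right\}.
\]
On this set, $\mu_\cL$ has a density bounded by $32\Delta/|\lambda|$.
\end{theorem}

If $\Delta/\delta$ is bounded, the excluded window has bounded length, whereas the spectrum extends to scale $\sqrt\Delta$. The conclusion holds up to the spectral edges. Here too unimodularity is essential: raising a single degree from $\delta$ to $3\delta$ in a regular tree creates an eigenvalue of order $\sqrt\delta$.

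The window must grow with $\Delta/\delta$. To see this, take $\Delta$ copies of the star with $k$ leaves, and for each vertex of the star add $\delta$ new vertices joined to its $\Delta$ copies. If $(k+1)\delta<\Delta$, the stars outnumber the new vertices. Hence $\sqrt k$ is an eigenvalue of all finite covers, with multiplicity proportional to their size. The universal cover therefore has an atom at $\sqrt k$.

Finally, both theorems transfer to finite graphs. For regular graphs of large girth, much more precise non-localization estimates are due to Brooks and Lindenstrauss \cite{BL}. For irregular graphs, the results of \cite{Bor,AS} require spectral information on the limit. The next statement requires none.

\begin{corollary}[Delocalization]\label{co:finite}
Let $G_n=(V_n,E_n)$ be finite graphs whose local weak limit $\cL$ is concentrated on trees. For each $n$, let $(\psi_k)$ be any orthonormal eigenbasis, with eigenvalues $(\lambda_k)$. Then for all $\varepsilon,t>0$,
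\[
\limsup_{n\to\infty}\frac1{|V_n|}\sum_{k\colon|\lambda_k|\ge t}\ \sum_{x\in V_n}|\psi_k(x)|^2\one_{(|\psi_k(x)|\ge\varepsilon)}\le\frac Ct.
\]
If the degrees lie in $\{\delta,\ldots,\Delta\}$ and $t>10^5(\Delta/\delta)^{3/2}$, the limit is $0$. In that case, only $o(|V_n|)$ eigenvectors with $|\lambda_k|\ge t$ satisfy $\|\psi_k\|_\infty\ge\varepsilon$.
\end{corollary}

Our constants are large and not optimized, so these results concern large degrees or large energies. We do not know whether the exponents in Corollaries \ref{co:moments} and \ref{co:perco} and in Theorem \ref{th:support} are optimal. In particular, we do not know whether a large minimum degree alone forces absolutely continuous spectrum.

The proofs use a single transport: each vertex $x$ distributes at most one unit of mass among its branches, according to the squared norm of $(A-z)^{-1}\e_x$. Singular spectrum at energy $t$ requires vertices that resemble the center of a star with $t^2$ leaves. Such vertices receive of order $t^2$ units, so they must be rare. The difficulty is that singular spectrum occupies a null set of energies. We overcome it by showing that the same cost is paid on a set whose Lebesgue measure is comparable to the singular mass.

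The idea of applying the Mass Transport Principle to the resolvent recursion comes from \cite{Sal}, whose transport is the limit of ours at an atom. Ratios of imaginary parts such as (\ref{df:theta}) below are classical in the study of trees \cite{ASW,FHS,KLW,AS}. Theorem \ref{th:mass} was also inspired by the structural $L^2$ bound of Ajanki, Erd\H os and Kr\"uger \cite{AEK} for the quadratic vector equation, which is the mean-field version of the recursion.

\section{Resolvent estimates on self-adjoint trees}
This section is deterministic. We fix a self-adjoint tree $T$. All quantities depend on a parameter $z\in\HH=\{\Im z>0\}$, which we often omit.

\subsection{The cavity equations}
Put $R_z=(A-z)^{-1}$, $G_x=(R_z\e_x)(x)$ and $m_x=\Im G_x$. For $y\in\partial x$, let $T_{y\to x}$ be the component of $y$ in $T\setminus x$. Removing the edges at $x$ is a finite-rank perturbation, so this subtree is self-adjoint. Let $v_{y\to x}=(A_{T_{y\to x}}-z)^{-1}\e_y$, extended by zero, and set $\zeta_{y\to x}=v_{y\to x}(y)\in\HH$. The standard cavity equations (see \cite[Section 2.1]{Sal}) are
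\begin{equation}\label{eq:cavity}
-\frac1{G_x}=z+\sum_{y\in\partial x}\zeta_{y\to x},\qquad
-\frac1{\zeta_{x\to y}}=z+\sum_{w\in\partial x\setminus y}\zeta_{w\to x}.
\end{equation}
Since $(A-z)v_{y\to x}=\e_y+\zeta_{y\to x}\e_x$, we also have
\begin{equation}\label{eq:vector}
R_z\e_y=v_{y\to x}-\zeta_{y\to x}R_z\e_x.
\end{equation}
For an edge $\{x,y\}$, put $\rho_{xy}=\zeta_{x\to y}\zeta_{y\to x}$ and $G_{xy}=-\zeta_{y\to x}G_x$. By (\ref{eq:cavity}), $G_x=\zeta_{x\to y}/(1-\rho_{xy})$. Hence
\begin{equation}\label{eq:edge}
G_{xy}=G_{yx}=\frac{\rho_{xy}}{\rho_{xy}-1},\qquad
\rho_{xy}=\frac{G_{xy}}{G_{xy}-1},\qquad
zG_x=\sum_{y\in\partial x}G_{xy}-1.
\end{equation}

\subsection{The transport and its cost}
For $y\in\partial x$, define
\begin{equation}\label{df:theta}
\theta_{xy}:=\frac{\Im\zeta_{y\to x}}{\Im z+\sum_{w\in\partial x}\Im\zeta_{w\to x}},\qquad N_x:=\sum_{y\in\partial x}\theta_{yx}.
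\end{equation}
The mass sent by $x$ is $\sum_y\theta_{xy}<1$, and the mass it receives is $N_x$.

\begin{lemma}[Reciprocity relations]\label{lm:rec}
For every edge $\{x,y\}$,
\begin{align}
\theta_{yx}\,m_y&=(1-\theta_{xy})\,|\zeta_{y\to x}|^2\,m_x,\label{eq:R1}\\
\theta_{xy}\,\theta_{yx}&=(1-\theta_{xy})(1-\theta_{yx})\,|\rho_{xy}|^2.\label{eq:R2}
\end{align}
\end{lemma}
\begin{proof}
Let $S_x$ be the denominator in (\ref{df:theta}). Taking imaginary parts in (\ref{eq:cavity}) gives $m_x=|G_x|^2S_x$ and
\[
\theta_{yx}S_y=\Im\zeta_{x\to y}=|\zeta_{x\to y}|^2(1-\theta_{xy})S_x.
\]
Multiplying by $|G_y|^2$ and using $\zeta_{x\to y}G_y=\zeta_{y\to x}G_x$ yields (\ref{eq:R1}). The product of (\ref{eq:R1}) with the same identity for $(y,x)$ is (\ref{eq:R2}).
\end{proof}

Now fix $t\ge10^5$, the energy at which we will work, and set
\[
\varphi(\zeta):=\frac{\zeta}{1-it\zeta},\qquad\Phi_x:=\sum_{y\in\partial x}\varphi(\zeta_{y\to x}).
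\]
The function $\varphi$ maps $\HH$ to $\HH$ and damps the values $|\zeta|\gg1/t$. At the center of a star with $t^2$ leaves and for $z$ near $t$, $|\Phi_x|$ is of order $t$. For $\zeta,\zeta_0\in\HH$, the bounds $\max(1,t|\zeta|)\le|1-it\zeta|\le1+t|\zeta|$ give
\begin{gather}
|\varphi(\zeta)|\le\min\left(|\zeta|,\tfrac1t\right),\qquad
\Im\varphi(\zeta)\ge\frac{t|\zeta|^2}{|1-it\zeta|^2}\ge\frac{t|\zeta|^2}{(1+t|\zeta|)^2},\label{eq:phi1}\\
|\zeta-\varphi(\zeta)|=\frac{t|\zeta|^2}{|1-it\zeta|}\le\min\big(|\zeta|,(1+t|\zeta|)\,\Im\varphi(\zeta)\big),\label{eq:phi2}\\
|\varphi'(\zeta_0)|\le1,\qquad
|\varphi(\zeta)-\varphi(\zeta_0)-\varphi'(\zeta_0)(\zeta-\zeta_0)|=\frac{t|\zeta-\zeta_0|^2}{|1-it\zeta||1-it\zeta_0|^2}\le t|\zeta-\zeta_0|^2.\label{eq:phi3}
\end{gather}

\begin{lemma}\label{lm:cost}
If $|G_x|\ge1$ and $1\le s\le t/4$, then $|\Phi_x|\le s+N_x/s$.
\end{lemma}
\begin{proof}
We claim that for each $y\in\partial x$,
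\[
\min\left(\tfrac14,s|G_{xy}|\right)\le\theta_{yx}+s^2\theta_{xy}.
\]
This is clear if $\theta_{xy}$ or $\theta_{yx}$ is at least $1/4$. Otherwise, (\ref{eq:R2}) gives $|\rho_{xy}|\le\frac43\sqrt{\theta_{xy}\theta_{yx}}\le\frac13$. Then $|G_{xy}|\le2\sqrt{\theta_{xy}\theta_{yx}}$ by (\ref{eq:edge}), and the claim follows.

Since $|G_{xy}|\ge|\zeta_{y\to x}|$, the left-hand side of the claim is at least $s|\varphi(\zeta_{y\to x})|$, by (\ref{eq:phi1}). It remains to sum over $y$.
\end{proof}

\subsection{From high peaks to sets of positive measure}
Fix a vertex $x$ and $\eta>0$, and abbreviate $\zeta_y=\zeta_{y\to x}$. In the integrals below, functions are evaluated at $z=\lambda+i\eta$. For $z_0=\lambda_0+i(\eta+\ell)$ with $\ell>0$, let
\[
\omega(d\lambda)=\frac1\pi\,\frac{\ell\,d\lambda}{(\lambda-\lambda_0)^2+\ell^2}.
\]
Then $h(z_0)=\int h\,d\omega$ for every harmonic function $h$ on $\HH$ that is bounded on $\{\Im z\ge\eta\}$.

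We will need Kolmogorov's weak-type inequality: for analytic $f\colon\HH\to\HH$ and $u>0$,
\begin{equation}\label{eq:weak}
\omega(|f|\ge u)\le2|f(z_0)|/u.
\end{equation}
Indeed, $h=\Re\frac f{f+iu}$ satisfies $0\le h\le\min(1,|f|/u)$, and $h\ge\frac12$ where $|f|\ge u$.

The next lemma says that the $\zeta_y$ fluctuate like orthogonal variables under the weight $m_x$.

\begin{lemma}\label{lm:variance}
For any complex numbers $(c_y)_{y\in\partial x}$, the function $D(z)=\sum_yc_y(\zeta_y(z)-\zeta_y(z_0))$ satisfies
\[
\int|D|^2m_x\,d\omega\le4\sum_{y\in\partial x}|c_y|^2\,\Im\zeta_y(z_0).
\]
\end{lemma}
\begin{proof}
Let $\xi=\sum_yc_y(\e_y+\zeta_y(z_0)\e_x)$. By (\ref{eq:vector}),
\[
R_z\xi=\sum_yc_yv_{y\to x}(z)-D(z)R_z\e_x.
\]
The vectors $v_{y\to x}$ have disjoint supports, so the two functions
\[
h(z):=\Im z\,\|R_z\xi\|^2=\Im\langle\xi|R_z\xi\rangle,\qquad
h_0(z):=\Im z\,\Big\|\sum_yc_yv_{y\to x}(z)\Big\|^2=\sum_y|c_y|^2\Im\zeta_y(z)
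\]
are harmonic, and bounded on $\{\Im z\ge\eta\}$. They agree at $z_0$, because $D(z_0)=0$. Since $m_x=\Im z\,\|R_z\e_x\|^2$, we have $|D|^2m_x\le2h+2h_0$. Now integrate against $\omega$.
\end{proof}

We now reach the key estimate. Its left-hand side only involves the energies where $m_x$ is large. Its last term is an integral against Lebesgue measure.

\begin{lemma}\label{lm:transfer}
Let $J=[t,t+1)$, $M\ge10^3$ and $\nu(d\lambda)=m_x\one_{(m_x>M)}\one_J(\lambda)\,d\lambda$. Then
\[
\int|\Phi_x|\,d\nu\le\frac t{2500}\,\nu(J)+\frac{2\cdot10^{10}}t\int_JN_x\,d\lambda.
\]
\end{lemma}
\begin{proof}
We may assume that $x$ is not isolated. Set $L=10^3$ and $s=10^{-5}t$. We perform a Calder\'on--Zygmund decomposition of $\nu$: consider the maximal dyadic subintervals $I$ of $J$ with $\nu(I)>L|I|$. They are disjoint. They cover $J\cap\{m_x>M\}$, because $m_x$ is continuous and $M\ge L$. Since $\nu(J)\le\int_\R m_x\,d\lambda=\pi$, none of them is $J$. By maximality,
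\[
L|I|<\nu(I)\le2L|I|.
\]
It suffices to prove the inequality with $J$ replaced by one such interval $I$.

Let $\lambda_0$ be the center of $I$, and define $z_0$ and $\omega$ with $\ell=|I|$. The density of $\omega$ is at least $1/(4|I|)$ on $I$, so $m_x(z_0)\ge\nu(I)/(4|I|)\ge L/4$. Consequently,
\begin{equation}\label{eq:z0}
\sum_{y\in\partial x}\Im\zeta_y(z_0)\le\frac1{|G_x(z_0)|}\le\frac4L.
\end{equation}

\paragraph{Comparing the peaks with $z_0$.} Let $D$ be as in Lemma \ref{lm:variance}, with $c_y=\varphi'(\zeta_y(z_0))$, and let $Q=\sum_y|\zeta_y-\zeta_y(z_0)|^2$. By (\ref{eq:phi3}),
\[
|\Phi_x-\Phi_x(z_0)|\le|D|+tQ.
\]
On $I$ we have $d\nu\le4|I|\,m_x\,d\omega$. Apply Lemma \ref{lm:variance} to $D$, and also to each single term of $Q$. Together with (\ref{eq:z0}), this shows that both $\int_I|D|^2d\nu$ and $\int_IQ\,d\nu$ are at most $64|I|/L\le64\,\nu(I)/L^2$. By Cauchy--Schwarz,
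\begin{equation}\label{eq:peaks}
\int_I|\Phi_x|\,d\nu\le\Big(|\Phi_x(z_0)|+\frac8L+\frac{64t}{L^2}\Big)\nu(I).
\end{equation}

\paragraph{Comparing $z_0$ with a typical energy.} Apply (\ref{eq:weak}) to $f=-1/G_x$ and to $f=-1/\Phi_x$, each time with $u=32|f(z_0)|$. Each exceptional set meets $I$ in a set of length at most $|I|/4$. Hence, on a subset of $I$ of length at least $|I|/2$,
\[
|G_x|\ge|G_x(z_0)|/32\ge1\qquad\text{and}\qquad|\Phi_x(z_0)|\le32|\Phi_x|.
\]
On this subset, Lemma \ref{lm:cost} gives $|\Phi_x(z_0)|\le32(s+N_x/s)$. Averaging over it and using $\nu(I)\le2L|I|$, we get
\[
|\Phi_x(z_0)|\,\nu(I)\le32s\,\nu(I)+\frac{128L}s\int_IN_x\,d\lambda.
\]
Insert this into (\ref{eq:peaks}). To conclude, note that $\frac8L+\frac{64t}{L^2}+32s\le\frac t{2500}$ and $\frac{128L}s\le\frac{2\cdot10^{10}}t$.
\end{proof}

\section{Proofs of the main results}
From now on, $(T,o)$ is a unimodular random tree with law $\cL$. For every $z\in\HH$, the Mass Transport Principle gives
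\begin{equation}\label{eq:budget}
\EE[N_o]=\EE\Big[\sum_{y\in\partial o}\theta_{oy}\Big]\le1.
\end{equation}

\subsection{Proof of Theorem \ref{th:mass}}
We keep $t\ge10^5$ fixed. The missing ingredient is that, on average, a high peak of $m_o$ comes with a value $|\Phi_o|$ of order at least $t$.

\begin{lemma}\label{lm:hubs}
If $|z|\ge t$ and $M\ge1$, then
\[
t\,\EE\big[m_o\one_{(m_o>M)}\big]\le200\,\EE\big[|\Phi_o|\,m_o\one_{(m_o>M)}\big]+\frac t4\,\EE\big[m_o\one_{(m_o>M/t^2)}\big].
\]
\end{lemma}
\begin{proof}
Let $x$ be a vertex with $m_x>M$, so that $|G_x|>1$. At most one neighbor $y$ has $\theta_{xy}>1/2$. We distinguish two cases.

\paragraph{First case: some $y\in\partial x$ has $\theta_{xy}>1/2$ and $|\zeta_{y\to x}|>t/4$.} Then $|G_{xy}|\ge2$, so $|\rho_{xy}|\le2$ by (\ref{eq:edge}), and $|\zeta_{x\to y}|\le8/t$. By (\ref{eq:R1}) with $x$ and $y$ exchanged,
\[
m_x\le2|\zeta_{x\to y}|^2m_y\le m_y.
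\]
Moreover, $t|\zeta_{x\to y}|^2\le81\,\Im\varphi(\zeta_{x\to y})$ by (\ref{eq:phi1}). Therefore
\begin{equation}\label{eq:case1}
t\,m_x\le162\sum_{y\in\partial x}\Im\varphi(\zeta_{x\to y})\,m_y\one_{(m_y>M)}.
\end{equation}

\paragraph{Second case: there is no such neighbor.} By (\ref{eq:cavity}),
\[
t-1\le\Big|\sum_y\zeta_{y\to x}\Big|\le|\Phi_x|+\sum_y|\zeta_{y\to x}-\varphi(\zeta_{y\to x})|.
\]
We bound the last sum using (\ref{eq:phi2}). A neighbor with $\theta_{xy}>1/2$ contributes at most $t/4$. The neighbors with $|\zeta_{y\to x}|\le16/t$ contribute at most $17\,\Im\Phi_x$ in total. For any other neighbor $y$, (\ref{eq:R1}) gives $|\zeta_{y\to x}|^2m_x\le2\theta_{yx}m_y$. Thus $m_y>M/t^2$, and the contribution of $y$ is at most
\[
|\zeta_{y\to x}|\le\frac t{16}|\zeta_{y\to x}|^2\le\frac{t\,\theta_{yx}m_y}{8m_x}.
\]
Since $t-1-t/4\ge t/2$, we obtain
\begin{equation}\label{eq:case2}
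t\,m_x\le36\,|\Phi_x|\,m_x+\frac t4\sum_{y\in\partial x}\theta_{yx}\,m_y\one_{(m_y>M/t^2)}.
\end{equation}

Now take $x=o$ and apply the Mass Transport Principle to the sums in (\ref{eq:case1}) and (\ref{eq:case2}). The first has expectation $\EE[\Im\Phi_o\,m_o\one_{(m_o>M)}]$. The second has expectation at most $\EE[m_o\one_{(m_o>M/t^2)}]$.
\end{proof}

To prove the theorem, let $J=[t,t+1)$ and define
\[
a(M):=\sup_{\eta>0}\ \EE\int_Jm_o(\lambda+i\eta)\,\one_{(m_o(\lambda+i\eta)>M)}\,d\lambda.
\]
This is a non-increasing function of $M$, bounded by $\pi$. Integrate Lemma \ref{lm:hubs} over $\lambda\in J$, then use Lemma \ref{lm:transfer} and (\ref{eq:budget}). For $M\ge10^3$, this gives
\[
a(M)\le\frac2{25}\,a(M)+\frac14\,a(M/t^2)+\frac{4\cdot10^{12}}{t^2}.
\]
Letting $M\to\infty$, we deduce that $\lim_{M\to\infty}a(M)\le6\cdot10^{12}/t^2$.

As $\eta\to0$, the measure $\pi^{-1}m_o\,d\lambda$ converges weakly to $\mu_{(T,o)}$. Also, $\pi^{-1}m_o$ converges almost everywhere to the density of the absolutely continuous part. We have $m_o\one_{(m_o>M)}\ge m_o-\min(m_o,M)$, and bounded convergence applies to the last term. Hence, for every $M$,
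\[
\liminf_{\eta\to0}\int_Jm_o\one_{(m_o>M)}\,d\lambda\ge\pi\,\mu^\sing_{(T,o)}\big((t,t+1)\big).
\]
By Fatou's lemma, $\sigma_\cL((t,t+1))\le2\cdot10^{12}/t^2$ for all $t\ge10^5$. The bound (\ref{eq:mass}) follows, since $\sigma_\cL$ is symmetric with total mass at most $1$, and a closed unit interval is covered by two open ones. Summing over unit intervals gives the tail bound.\qed

\subsection{Proof of Theorem \ref{th:support}}
On a tree with degrees at most $\Delta$ we have $\|A\|<2\sqrt\Delta$. We may therefore assume that $t_0:=10^5(\Delta/\delta)^{3/2}<2\sqrt\Delta$. This implies $\Delta\le\delta^{3/2}/96$, and in particular $\delta\ge2$.

Fix $z=\lambda+i\eta$ with $t_0<|\lambda|<2\sqrt\Delta$ and $0<\eta\le1$, and put $r=|z|$. Note that $40\le r\le\sqrt{5\Delta}$. We will show that
\begin{equation}\label{eq:L1}
\EE|G_o|\le100\Delta/r.
\end{equation}
For $y\in\partial x$, define
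\[
U_{xy}:=|G_x|\sqrt{\frac{1-\theta_{xy}}{\theta_{xy}}},\qquad
V_{xy}:=|G_x|\sqrt{\frac{\theta_{xy}}{1-\theta_{xy}}},\qquad
W_x:=\max_{y\in\partial x}\frac{|G_x|}{\sqrt{1-\theta_{xy}}}.
\]
For distinct neighbors $x,w$ of $y$, put $p_{xyw}:=\theta_{yw}/(1-\theta_{yx})$, so that $\sum_{w\in\partial y\setminus x}p_{xyw}\le1$. Then
\begin{equation}\label{eq:UV}
V_{yx}=|\zeta_{y\to x}|^2\,U_{xy},\qquad V_{yx}=U_{yw}\sqrt{p_{xyw}\,p_{wyx}}.
\end{equation}
The first identity follows from (\ref{eq:R2}) and $|G_y\rho_{xy}|=|G_x||\zeta_{y\to x}|^2$. The second is immediate from the definitions.

By (\ref{eq:cavity}), we have $|\zeta_{y\to x}|\le1/\eta$ and $\Im\zeta_{y\to x}\ge\eta/(r+\Delta/\eta)^2$. So at fixed $z$, each $\theta_{xy}$ stays away from $0$ and $1$, and all expectations below are finite. We obtain (\ref{eq:L1}) by comparing $\EE[W_o]$ and $\EE|G_o|$ in both directions.

\begin{lemma}\label{lm:upper}
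We have $\EE[W_o]\le136\,(\Delta/\delta)^{3/2}\,\EE|G_o|$.
\end{lemma}
\begin{proof}
Let $y_\star$ maximize $\theta_{xy}$ over $y\in\partial x$. There are at least $\delta/2$ other neighbors. Their weights $\theta_{xy}$ are at most $1/2$, and add up to at most $1-\theta_{xy_\star}$. By convexity of $\theta\mapsto\theta^{-1/2}$ and by Cauchy--Schwarz, respectively,
\begin{equation}\label{eq:sums}
\sum_{y\in\partial x}U_{xy}\ge\frac{\delta^{3/2}}4\,W_x,\qquad
\sum_{y\in\partial x}V_{xy}\le W_x+\sqrt{2\Delta}\,|G_x|.
\end{equation}
Next, (\ref{eq:cavity}) gives $1\le|\zeta_{y\to x}|\big(r+\sum_{w\in\partial y\setminus x}|\zeta_{w\to y}|\big)$. We square this, and use Cauchy--Schwarz with $\sum_w\sqrt{p_{xyw}}\le\sqrt\Delta$:
\[
1\le2r^2|\zeta_{y\to x}|^2+2\sqrt\Delta\sum_{w\in\partial y\setminus x}\frac{|\zeta_{y\to x}|^2|\zeta_{w\to y}|^2}{\sqrt{p_{xyw}}}.
\]
Multiplying by $U_{xy}$ and applying (\ref{eq:UV}) yields
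\[
U_{xy}\le2r^2V_{yx}+2\sqrt\Delta\sum_{w\in\partial y\setminus x}\sqrt{p_{wyx}}\;V_{wy}.
\]
We sum over $x\in\partial y$, using $\sum_x\sqrt{p_{wyx}}\le\sqrt\Delta$, and take $y=o$. By the Mass Transport Principle,
\[
\EE\Big[\sum_{y\in\partial o}U_{oy}\Big]\le2(r^2+\Delta)\,\EE\Big[\sum_{y\in\partial o}V_{oy}\Big].
\]
With (\ref{eq:sums}) and $r^2\le5\Delta$, this gives
\[
\tfrac14\delta^{3/2}\,\EE[W_o]\le12\Delta\,\EE[W_o]+17\Delta^{3/2}\,\EE|G_o|.
\]
The claim follows, because $12\Delta\le\delta^{3/2}/8$.
\end{proof}

\begin{lemma}\label{lm:lower}
We have $r\,\EE|G_o|\le34\Delta+444\,\EE[W_o]$.
\end{lemma}
\begin{proof}
Set
\[
X_{xy}:=|\zeta_{y\to x}|\,U_{xy}=|G_{xy}|\sqrt{\frac{1-\theta_{xy}}{\theta_{xy}}},\qquad
Z_{xy}:=X_{xy}\Big(|\zeta_{y\to x}|+\frac1r\Big).
\]
By the Mass Transport Principle, we may define
\[
\cZ:=\EE\Big[\sum_{y\in\partial o}\theta_{yo}Z_{oy}\Big]=\EE\Big[\sum_{x\in\partial o}\theta_{ox}Z_{xo}\Big].
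\]

\paragraph{An estimate on a single edge.} We claim that for $0<p\le1$,
\begin{equation}\label{eq:single}
|\zeta_{y\to x}|\ge rp/8\quad\Longrightarrow\quad\sqrt p\,(1-\theta_{xy})X_{xy}\le1+5\,\theta_{yx}Z_{xy}.
\end{equation}
This is trivial if $X_{xy}<1$. Otherwise,
\[
|1-G_{xy}|\le X_{xy}\Big(1+\sqrt{\tfrac{\theta_{xy}}{1-\theta_{xy}}}\Big)\le X_{xy}\sqrt{\tfrac2{1-\theta_{xy}}}.
\]
By (\ref{eq:R2}) and (\ref{eq:edge}), it follows that
\[
\frac{\theta_{yx}}{1-\theta_{yx}}=\frac{X_{xy}^2}{|1-G_{xy}|^2}\ge\frac{1-\theta_{xy}}2,
\]
and so $1-\theta_{xy}\le3\theta_{yx}$. Moreover, $\sqrt p\le\sqrt{8|\zeta_{y\to x}|/r}\le\sqrt2\,(|\zeta_{y\to x}|+1/r)$. This proves (\ref{eq:single}).

\paragraph{From $G$ to $\cZ$.} By (\ref{eq:edge}), $r|G_o|\le1+\sum_y|G_{oy}|$. If both $\theta_{xy}$ and $\theta_{yx}$ exceed $2/3$, then $|\rho_{xy}|>2$ by (\ref{eq:R2}), and hence $|G_{xy}|\le2$. Since $G_{xy}=G_{yx}$, the Mass Transport Principle gives
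\[
r\,\EE|G_o|\le1+2\Delta+2\,\EE\Big[\sum_{y\in\partial o}|G_{oy}|\one_{(\theta_{oy}\le2/3)}\Big].
\]
The neighbors with $|\zeta_{y\to o}|<r\theta_{oy}/8$ contribute at most $r|G_o|/8$ to the sum. For the others, (\ref{eq:single}) with $p=\theta_{oy}\le2/3$ gives $|G_{oy}|\le3^{3/2}(1+5\theta_{yo}Z_{oy})$. Thus $\frac34r\,\EE|G_o|\le1+2\Delta+11(\Delta+5\cZ)$, and
\begin{equation}\label{eq:GZ}
r\,\EE|G_o|\le19\Delta+74\cZ.
\end{equation}

\paragraph{From $\cZ$ to $W$.} Let $x\in\partial y$ and write $b=|\zeta_{y\to x}|$. By (\ref{eq:UV}), $bX_{xy}=V_{yx}$. If $b\ge1/(2r)$, then $Z_{xy}\le3V_{yx}\le3W_y$.

Suppose instead that $b<1/(2r)$, so that $Z_{xy}\le\frac3{2r}X_{xy}$. Let $B$ be the set of $w\in\partial y\setminus x$ with $|\zeta_{w\to y}|\ge rp_{xyw}/8$. By (\ref{eq:cavity}),
\[
\sum_{w\in B}|\zeta_{w\to y}|\ge\frac1b-r-\frac r8\ge\frac7{16b},
\qquad\text{so}\qquad
X_{xy}\le\frac{16}7\sum_{w\in B}V_{yx}|\zeta_{w\to y}|.
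\]
For $w\in B$, we use (\ref{eq:UV}) and then (\ref{eq:single}) on the edge $(y,w)$:
\[
V_{yx}|\zeta_{w\to y}|\le\sqrt{p_{xyw}}\;X_{yw}\le\frac{1+5\theta_{wy}Z_{yw}}{1-\theta_{yw}}.
\]
In both cases, we have shown that
\[
\theta_{yx}Z_{xy}\le3\theta_{yx}W_y+\frac4r\sum_{w\in\partial y\setminus x}p_{wyx}\,(1+5\theta_{wy}Z_{yw}).
\]
Summing over $x\in\partial y$ and taking $y=o$, we get $\cZ\le3\,\EE[W_o]+\frac4r(\Delta+5\cZ)$. Since $r\ge40$, this gives $\cZ\le6\,\EE[W_o]+\Delta/5$. Inserting this into (\ref{eq:GZ}) completes the proof.
\end{proof}

We have $444\cdot136\,(\Delta/\delta)^{3/2}\le0.61\,r$, so Lemmas \ref{lm:upper} and \ref{lm:lower} together imply (\ref{eq:L1}).

Let $O=\{t_0<|\lambda|<2\sqrt\Delta\}$. By (\ref{eq:L1}) and Fatou's lemma, the boundary value $G_o(\lambda+i0)$ is almost surely integrable on $O$. This excludes singular spectrum in $O$, by a classical argument which we recall.

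For $\varepsilon>0$, the function $G_o/(1-i\varepsilon G_o)$ is the Stieltjes transform of a probability measure $\mu_\varepsilon$. Its modulus is at most $\min(|G_o|,1/\varepsilon)$. Hence $\mu_\varepsilon$ is absolutely continuous, with density at most $|G_o(\lambda+i0)|/\pi$. As $\varepsilon\to0$, $\mu_\varepsilon$ converges weakly to $\mu_{(T,o)}$. On the open set $O$, the measure $\mu_{(T,o)}$ is therefore dominated by $\pi^{-1}|G_o(\lambda+i0)|\,d\lambda$.

Almost surely, the same holds at every vertex, so the spectrum of $A$ in $O$ is purely absolutely continuous. Taking expectations and using (\ref{eq:L1}) gives the bound on the density of $\mu_\cL$.\qed

\subsection{Proofs of the corollaries}
\paragraph{Corollaries \ref{co:moments} and \ref{co:perco}.} Write $d_k=\EE[\deg(o)^k]$, and assume $0<d_2<\infty$. Counting closed walks and using the Mass Transport Principle,
\[
\int\lambda^2d\mu_\cL=d_1,\qquad
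\int\lambda^4d\mu_\cL=\EE\Big[\deg(o)^2+\sum_{y\in\partial o}(\deg(y)-1)\Big]\le2d_2.
\]
Suppose that $\mu_{(T,o)}$ is almost surely singular. Then $\mu_\cL=\sigma_\cL$, and Theorem \ref{th:mass} gives, for every $u>0$,
\[
d_1\le\int\min(\lambda^2,u^2)\,d\mu_\cL+\frac{2d_2}{u^2}\le\int_0^u2t\,\frac Ct\,dt+\frac{2d_2}{u^2}=2Cu+\frac{2d_2}{u^2}.
\]
With $u=d_2^{1/3}$, we get $d_1^3\le(2C+2)^3d_2$. This proves Corollary \ref{co:moments}.

For a percolation of edge density $p$ on the $d$-regular tree, $d_1=pd$ and $d_2\le d\,d_1$. So $d_1^3/d_2\ge p^2d$, and Corollary \ref{co:perco} follows.\qed

\paragraph{Corollary \ref{co:finite}.} For a probability measure $\mu$, let $\Psi(\mu)$ be the total mass of its atoms that lie in $\{|\lambda|\ge t\}$ and have mass at least $\varepsilon^2$.

The functional $\Psi$ is upper semicontinuous. Indeed, at most $\varepsilon^{-2}$ atoms contribute. Along a weakly convergent sequence, we can extract a subsequence on which their positions and masses converge. The limit measure then dominates the sum of the limiting atoms.

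Since $\mu_{(G_n,x)}=\sum_k|\psi_k(x)|^2\delta_{\lambda_k}$, the quantity to be bounded is at most $|V_n|^{-1}\sum_x\Psi(\mu_{(G_n,x)})$. By continuity of the spectral measure and the Portmanteau theorem, its upper limit is at most
\[
\EE\big[\Psi(\mu_{(T,o)})\big]\le\sigma_\cL(\{|\lambda|\ge t\}).
\]
Theorems \ref{th:mass} and \ref{th:support} now give the two bounds. For the last assertion, note that each eigenvector with $\|\psi_k\|_\infty\ge\varepsilon$ contributes at least $\varepsilon^2$ to the double sum.\qed

\begin{thebibliography}{99}
\bibitem{ASW} M.~Aizenman, R.~Sims and S.~Warzel. Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs. \emph{Probab. Theory Related Fields} 136, 2006.
\bibitem{AW} M.~Aizenman and S.~Warzel. Resonant delocalization for random Schr\"odinger operators on tree graphs. \emph{J. Eur. Math. Soc.} 15, 2013.
\bibitem{AEK} O.~Ajanki, L.~Erd\H os and T.~Kr\"uger. Quadratic vector equations on complex upper half-plane. \emph{Mem. Amer. Math. Soc.} 261, 2019.
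\bibitem{AL} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12, 2007.
\bibitem{AS} N.~Anantharaman and M.~Sabri. Quantum ergodicity on graphs: from spectral to spatial delocalization. \emph{Ann. of Math.} 189, 2019.
\bibitem{AB} A.~Arras and C.~Bordenave. Existence of absolutely continuous spectrum for Galton--Watson random trees. \emph{Comm. Math. Phys.} 403, 2023.
\bibitem{ABS} N.~Avni, J.~Breuer and B.~Simon. Periodic Jacobi matrices on trees. \emph{Adv. Math.} 370, 2020.
\bibitem{BO} S.~Becker and I.~Oltman. Quantum percolation conjecture on regular trees. arXiv:2609.38017, 2026.
\bibitem{Bor} C.~Bordenave. On quantum percolation in finite regular graphs. \emph{Ann. Henri Poincar\'e} 16, 2015.
\bibitem{Survey} C.~Bordenave. Spectrum of random graphs. In \emph{Advanced topics in random matrices}, Panor. Synth\`eses 53, 2017.
\bibitem{BSV} C.~Bordenave, A.~Sen and B.~Vir\'ag. Mean quantum percolation. \emph{J. Eur. Math. Soc.} 19, 2017.
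\bibitem{BCS} E.~Bordiga, G.~Cipolloni and M.~Salvi. Sharp threshold for the emergence of absolutely continuous spectrum in Galton--Watson trees. arXiv:2612.26946, 2026.
\bibitem{BF} J.~Breuer and R.~L. Frank. Singular spectrum for radial trees. \emph{Rev. Math. Phys.} 21, 2009.
\bibitem{BL} S.~Brooks and E.~Lindenstrauss. Non-localization of eigenfunctions on large regular graphs. \emph{Israel J. Math.} 193, 2013.
\bibitem{FHS} R.~Froese, D.~Hasler and W.~Spitzer. Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem. \emph{Comm. Math. Phys.} 269, 2007.
\bibitem{Hag} O.~H\"aggstr\"om. Infinite clusters in dependent automorphism invariant percolation on trees. \emph{Ann. Probab.} 25, 1997.
\bibitem{Keller} M.~Keller. Absolutely continuous spectrum for multi-type Galton Watson trees. \emph{Ann. Henri Poincar\'e} 13, 2012.
\bibitem{KLW} M.~Keller, D.~Lenz and S.~Warzel. Absolutely continuous spectrum for random operators on trees of finite cone type. \emph{J. Anal. Math.} 118, 2012.
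\bibitem{Klein} A.~Klein. Extended states in the Anderson model on the Bethe lattice. \emph{Adv. Math.} 133, 1998.
\bibitem{Sal} J.~Salez. Spectral atoms of unimodular random trees. \emph{J. Eur. Math. Soc.} 22, 2020.
\end{thebibliography}
\end{document}
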